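\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\bE}{\mathbf E}
\newcommand{\sC}{\mathsf C}
\newcommand{\sm}{\mathsf m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sA}{\mathsf A}
\newcommand{\su}{\mathsf u}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
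\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Equilibration of the Gibbs sampler for a binary spike]{Equilibration times of the Gibbs sampler for\\ spiked matrices with a binary spike}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-block Gibbs sampler for the posterior of an $n\times d$ spiked matrix with a binary spike, or equivalently of a symmetric mixture of two Gaussians. The aspect ratio $\alpha=n/d$ and the signal-to-noise ratio $\lambda$ are fixed, and the initial labels are uniformly random. For $\alpha\ge2$ and every $\lambda$, we find the time needed to come within relative entropy $o(n)$ of the posterior. Up to the spectral threshold $\alpha\lambda^2=1$, any diverging number of sweeps suffices. Everywhere above it, the time is $\Theta(\log n)$. For $\alpha<2$ the same holds on an explicit range of $\lambda$ that extends past the threshold. As a consequence, the sampler attains the Bayes-optimal estimation error down to the information-theoretic threshold, without a warm start or annealing. Above the threshold, the chain starts in a region that is expected to be glassy. We show that every state it reaches there is unstable towards the spike, and that the only states correlated with the spike in which it can then settle are the equilibrium ones.
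\end{abstract}

\maketitle

\section{Introduction}

Recovering a rank-one signal from a noisy matrix is one of the basic problems of high-dimensional statistics~\cite{Joh}. We consider the version in which one observes
\begin{equation}\label{eq:model}
Y=\sqrt{\lambda/d}\;xu^T+W\in\mathbb R^{n\times d}.
\end{equation}
Here $x$ is uniform on $\{\pm1\}^n$, and $u\in\mathbb R^d$ and $W$ have i.i.d.\ standard Gaussian entries, all independent. The rows of $Y$ are samples from a mixture of two Gaussians with centers $\pm\sqrt{\lambda/d}\,u$, and the spike $x$ is the vector of cluster labels.

When $n/d=\alpha$ is fixed, the statistical picture is complete. The top singular vector of $Y$ correlates with $x$ exactly when $\alpha\lambda^2>1$~\cite{BBP,BGN}, and below this threshold no estimator does. Above it the optimal error is known~\cite{Mio}, and approximate message passing (AMP) with a spectral initialization attains it~\cite{MV}.

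Much less is known about the standard Bayesian method, which is to run a Markov chain for the posterior from an uninformative, or cold, start. Simulations of a related model in~\cite{DKMZ} suggested that such chains are as good as message passing. Later work in physics predicted that they can fail where AMP succeeds, because a cold chain first meets glassy states that are uncorrelated with the signal~\cite{AFUZ,SBC}. Rajaraman and Wu~\cite{RW} ask whether Glauber dynamics, run for polynomial time on a natural posterior, is Bayes-optimal. Rigorous results for spiked matrices fall into two groups.
\begin{enumerate}[(a)]
\item \emph{Spherical spikes.} Liang, Sen and Sur~\cite{LSS} describe Langevin dynamics on bounded time intervals from a warm start. Gheissari, Grant and Yu~\cite{GGY}, whose paper is the starting point of this one, prove $O(\log n)$ mixing from a cold start when the signal-to-noise ratio is a large constant. Chen, Giapitzakis and Shen~\cite{CGS} find the limiting overlap from a cold start down to the spectral threshold. These works use that the dynamics can be diagonalized in the eigenbasis of the matrix.
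\item \emph{Binary spikes.} For the spiked Wigner model, Glauber dynamics finds a nontrivial correlation when it is run at a temperature high enough that the noise alone mixes rapidly~\cite{LMRRW,RW}. Above the threshold, this excludes the posterior. For the posterior itself, rapid mixing is known with strong side information~\cite{BER}, and from a spectral initialization at large signal-to-noise ratio~\cite{PS}. Li~\cite{Li} samples it at every supercritical signal strength with a purpose-built algorithm based on AMP.
\end{enumerate}
For Gaussian mixtures, Mou et al.~\cite{Mou} prove polynomial mixing of a reflected random walk for a power posterior. Posterior sampling for mixtures is also the subject of the very recent preprint~\cite{GMM}. We have not compared its statements with ours, and we use nothing from it.

In this paper we treat a binary spike, the true posterior, a cold start and the sharp threshold at the same time. The chain is the usual Gibbs sampler for mixtures~\cite{DR}, with no modification.

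\subsection{Main results}
Let $n,d\to\infty$ with $n/d=\alpha$. Put $J=\sqrt{\lambda/d}\,Y$ and $\kappa=1+\alpha\lambda$. The posterior of $(x,u)$ is
\[
\pi(\sigma,dw)\propto\exp\Big(\sigma^TJw-\frac\kappa2w^Tw\Big)dw,\qquad\sigma\in\{\pm1\}^n,\ w\in\mathbb R^d .
\]
We also write $\pi$ for its marginals. The Gibbs sampler starts from a uniform $\sigma^0\in\{\pm1\}^n$, independent of the data. Each sweep consists of the two half-steps
\begin{equation}\label{eq:gibbs}
w^t\sim\cN\big(\kappa^{-1}J^T\sigma^t,\ \kappa^{-1}I_d\big),\qquad
\p(\sigma^{t+1}_i=\pm1)=\frac{1\pm\tanh (Jw^t)_i}{2}\ \text{ independently in }i.
\end{equation}

\begin{definition}
Let $\nu_t$ be the law of $\sigma^t$ given $J$. The distance to equilibrium is the relative entropy per site,
\[
D_n(t)=\frac1n\,\E\,\KL(\nu_t\,\|\,\pi).
\]
\end{definition}

This quantity is non-increasing in $t$, and it is unchanged if $\sigma^t$ is replaced by the pair $(\sigma^t,w^t)$. Above the threshold we assume
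\begin{equation}\label{eq:cond}
\alpha\lambda>\frac{p(p-1)}{p+1},\qquad\text{where } p=\sqrt{2\alpha\lambda^2-1}.
\end{equation}
This is no restriction when $\alpha\ge2$, since then $\alpha\lambda>p$.

\begin{theorem}\label{thm:main}
Fix $\alpha,\lambda>0$.
\begin{enumerate}
\item If $\alpha\lambda^2\le1$, then $D_n(t_n)\to0$ for every sequence $t_n\to\infty$.
\item Suppose $\alpha\lambda^2>1$, and that $\alpha\ge2$ or, more generally, that \eqref{eq:cond} holds. Then there are constants $0<c_0<C_0$ such that
\[
\liminf_{n\to\infty}D_n(\lfloor c_0\log n\rfloor)>0\qquad\text{and}\qquad\lim_{n\to\infty}\ \sup_{t\ge C_0\log n}D_n(t)=0 .
\]
\end{enumerate}
\end{theorem}

To state the consequence for estimation, let $\psi(a)=\E\tanh(a+\sqrt a\,g)$ with $g\sim\cN(0,1)$. This function is strictly increasing and concave, with $\psi(0)=0$ and $\psi'(0)=1$~\cite{DAM}. For $\theta\ge0$, let $q(\theta)$ be the largest solution in $[0,1]$ of
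\begin{equation}\label{eq:fp}
q=\psi\Big(\theta+\frac{\alpha\lambda^2q}{1+\alpha\lambda q}\Big),
\end{equation}
and set $q_*=q(0)$. The right side is strictly concave in $q$. Hence there is at most one positive solution, $q(\cdot)$ is continuous, and $q_*>0$ if and only if $\alpha\lambda^2>1$.

\begin{theorem}\label{thm:bayes}
Let $t_n\to\infty$ in case (1) of Theorem~\ref{thm:main}, and let $t_n\ge C_0\log n$ in case (2). Then $\sigma=\sigma^{t_n}$ satisfies $|x^T\sigma|/n\to q_*$ in probability, and
\[
\frac1{n^2}\,\E\big\|\E[\sigma\sigma^T\mid J]-\E[xx^T\mid J]\big\|_F^2\longrightarrow0 .
\]
\end{theorem}

Averaging $\sigma\sigma^T$ over $k$ independent runs therefore estimates $xx^T$ with the Bayes-optimal mean squared error per entry, up to $1/k+o(1)$.

\begin{remark}
For every $\alpha>0$, condition \eqref{eq:cond} holds on an interval of $\lambda$ that starts at the threshold, where $p=1$. For $\alpha=1$ this interval contains $(1,4]$. The condition is used only in Lemma~\ref{lem:stable}. Without it, we still prove that the overlap with $x$ becomes macroscopic within $O(\log n)$ sweeps whenever $\alpha\lambda^2>1$; see Proposition~\ref{prop:escape}.
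\end{remark}

\begin{remark}
Relative entropy $o(n)$ is weaker than the total variation mixing proved in \cite{GGY,PS} at large signal strength, and we do not prove the latter. We also do not treat $\alpha<2$ outside \eqref{eq:cond}, or single-site dynamics for the spiked Wigner model.
\end{remark}

\subsection{Outline and proof ideas}
Without the spike, the marginal of $\sigma$ is a Gaussian Hopfield model, which is expected to be a spin glass when $\alpha\lambda^2>1$. A cold chain spends order $\log n$ sweeps in that landscape, so there is no equilibrium to perturb around. We never solve this glassy dynamics. Instead we classify the states in which it can pause.

\subsubsection{A monotone single-site process}
In Section~\ref{sec:dmft} we show that the run satisfies the equations of dynamical mean-field theory, up to small errors, for $(\log n)^2$ sweeps. The method is Gaussian conditioning~\cite{Bol,BM}; compare~\cite{CCM,GTM} for bounded times. We do not need the run to stay close to an exact solution. The important feature is that the memory kernels are nonnegative. The single-site process is therefore monotone, although $J$ has entries of both signs.

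\subsubsection{Local equilibria}
Only $O(n)$ entropy can be dissipated, so the chain looks stationary at all but $O(1)$ sweeps. This idea comes from the locally stationary distributions of~\cite{LMRRW}. In Section~\ref{sec:local} we show that at these sweeps the time averages solve the TAP equations~\cite{TAP}. We then show that a strictly stable solution reached by the chain has Gaussian cavity fields. That glassy dynamics only reaches marginally stable states is a prediction going back to~\cite{CK}. Our argument with correlated copies is inspired by Huang and Sellke~\cite{HS}, who proved a form of this prediction for spherical Langevin dynamics on bounded time scales.

\subsubsection{Leaving the glassy states}
In Section~\ref{sec:escape} we show that every reachable state with zero overlap amplifies the overlap. Testing threshold states for stability towards the signal is the criterion used heuristically in~\cite{SBC}. The overlap then grows geometrically from size $n^{-1/2}$, as it does for AMP in~\cite{LFW}. The main step comes afterwards. We use monotonicity to couple the single-site process with its mirror image, and deduce that any later state with nonzero overlap is strictly stable. Its local fields therefore have the equilibrium law.

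\subsubsection{From local fields to relative entropy}
In Section~\ref{sec:entropy} we reveal a noisy copy of the current configuration and keep running the sampler with this side information. The TAP equations then bound from below the error of estimating the configuration, and integrating this error gives its entropy. The integration is the I-MMSE argument of~\cite{GSV,DAM}, applied here to the law of the chain.

\section{Preliminary computations for a single site}\label{sec:dmft}

On $\mathbb R^n$ and $\mathbb R^d$, the inner product $\ip\cdot\cdot$ is divided by the dimension, and $\|\cdot\|$ is its norm. We write $|\cdot|$ for the Euclidean norm and $\|J\|$ for the operator norm. Constants $c,C>0$ do not depend on $n$ and may change from line to line. Let $T=\lfloor(\log n)^2\rfloor$.

Changing the sign of a row of $J$ together with the corresponding labels preserves the dynamics. We may therefore take $x=(1,\dots,1)$ when analyzing it. Set
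\[
M_t=\ip x{\sigma^t},\quad h_t=\lambda\ip u{w^t},\quad H^t=Jw^t,\quad \chi^t=\kappa w^t-J^T\sigma^t,\quad C^\sigma_{ts}=\ip{\sigma^t}{\sigma^s},\quad C^w_{ts}=\ip{w^t}{w^s}.
\]
The $\chi^t$ are i.i.d.\ $\cN(0,\kappa I_d)$. We realize the second half-step as $\sigma_i^{t+1}=\sign(H_i^t+\ell_i^t)$, where the $\ell^t_i$ are i.i.d.\ with distribution function $(1+\tanh)/2$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:apriori}
With probability $1-Ce^{-cn}$ the following holds for all $t\le T$. We have $\|J\|,\|u\|,\|w^t\|\le C$. The vector $\sigma^t$ is at distance at least $c$ from the span of the other $\sigma^s$, $s\le T$, and likewise for $w^t$.
\end{lemma}

In particular, the restrictions of $C^\sigma$ and $C^w$ to times $0,\dots,t$ have smallest eigenvalue at least $c/(t+1)$.

Given $(M,h,C^\sigma,C^w)$ and two triangular arrays $G,R$, define the scalar \emph{effective process}
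\begin{equation}\label{eq:eff}
\begin{aligned}
H(t)&=h_t+\eta(t)+\sum_{s\le t}G_{ts}\sigma(s),\qquad \sigma(t+1)=\sign(H(t)+\ell(t)),\\
\kappa w(t)&=\alpha\lambda M_t\su+\zeta(t)+\sum_{s<t}R_{ts}w(s)+\chi(t).
\end{aligned}
\end{equation}
Here $\sigma(0),\ell,\su,\chi$ are distributed as single coordinates of $\sigma^0,\ell,u,\chi$. The processes $\eta$ and $\zeta$ are centered Gaussian with covariances $\lambda C^w$ and $\alpha\lambda C^\sigma$. All six are independent, and $\sE$ denotes expectation over them with the parameters frozen.

Let $F_t(h')$ be the value of $\sE\sigma(t+1)$ when $h$ is replaced by $h'$. It is an odd function of $h'$. With $\xi(s)=\sigma(s+1)-\tanh H(s)$, define for $s\le t$ the responses
\[
r_{ts}=\partial_sF_t(h)=\sE[\sigma(t+1)\xi(s)],\qquad \gamma_{ts}=\frac{\partial w(t)}{\partial\zeta(s)}=\kappa^{-1}\sE[w(t)\chi(s)].
\]
The first formula comes from differentiating the probability of a spin path given $\eta$. The same computation bounds all first and second partial derivatives of $F_t$ by $2$. We also use that changing the field at each time $s$ by at most $a_s$ changes the law of $(\eta,\sigma)$ by at most $\sum_s a_s$ in total variation.

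\begin{proposition}\label{prop:dmft}
There are random arrays $G,R$ and a tight sequence $\Theta_n$ such that, on the event of Lemma~\ref{lem:apriori}, the following are at most $\Theta_n(t+1)^C/\sqrt n$ in absolute value for all $s\le t\le T$:
\begin{gather*}
M_t-\sE\sigma(t),\qquad h_t-\lambda\sE[\su w(t)],\qquad C^\sigma_{ts}-\sE[\sigma(t)\sigma(s)],\qquad C^w_{ts}-\sE[w(t)w(s)],\\
\gamma_{ts}-\kappa^{-1}\ip{w^t}{\chi^s},\qquad G_{ts}-\lambda\gamma_{ts},\qquad R_{ts}-\alpha\lambda r_{t-1,s}\quad(s<t),
\end{gather*}
and the Kolmogorov distance between the empirical law of $(\sigma^s_i,H^s_i)_{s\le t}$ and the law of $(\sigma(s),H(s))_{s\le t}$.

For fixed $t$, the parameters up to time $t$ converge in probability to constants, with $M,h\to0$. The vectors $\sqrt n(M_s-\sE\sigma(s))_{s\le t}$ and $\sqrt n(h_s-\lambda\sE[\su w(s)])_{s\le t}$ converge jointly to independent centered Gaussian vectors, and the first has covariance $\lim C^\sigma$.
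\end{proposition}

\begin{proof}
Let $e^0,e^1,\dots$ and $f^0,f^1,\dots$ be the Gram--Schmidt bases of $(\sigma^t)$ and $(w^t)$. Reveal $\sigma^0,\ell,u,\chi$, and then $W^Te^0,Wf^0,W^Te^1,\dots$ in turn. Obtain $\hat g^s$ from $W^Te^s/\sqrt n$ by replacing its component in the span of $f^0,\dots,f^{s-1}$ with an independent standard Gaussian one. Obtain $g^s$ from $Wf^s/\sqrt d$ in the same way, using the span of $e^0,\dots,e^s$. Each of these vectors is standard Gaussian given all that precedes it. So they are independent of each other and of $\sigma^0,\ell,u,\chi$.

For $s\le k$ we have $\ip{e^s}{Wf^k/\sqrt d}=\alpha^{-1/2}\ip{\hat g^s}{f^k}$. For $s<k$ we have $\ip{f^s}{W^Te^k/\sqrt n}=\alpha^{1/2}\ip{g^s}{e^k}$. Expanding $w^t$ and $\sigma^t$ in the two bases gives
\begin{align*}
H^t&=h_tx+\sqrt\lambda\sum_{k\le t}\ip{w^t}{f^k}g^k+\sqrt{\lambda/\alpha}\sum_{s\le t}\big(\ip{\hat g^s}{w^t}+\epsilon_{ts}\big)e^s,\\
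J^T\sigma^t&=\alpha\lambda M_tu+\sqrt{\alpha\lambda}\sum_{k\le t}\ip{\sigma^t}{e^k}\hat g^k+\alpha\sqrt\lambda\sum_{s<t}\big(\ip{g^s}{\sigma^t}+\hat\epsilon_{ts}\big)f^s .
\end{align*}
Each of $\epsilon_{ts},\hat\epsilon_{ts}$ is a combination, with bounded coefficients, of $O(t+1)$ variables of the form $\ip{g^k}{e^l}$ with $l\le k\le t$, or $\ip{\hat g^k}{f^l}$ with $l<k\le t$. These variables are centered Gaussians of variance $O(1/n)$. Define $G$ and $R$ by rewriting the last sum in each line in terms of the $\sigma^s$ and the $w^s$. Then every coordinate of the run solves \eqref{eq:eff} exactly, driven by the i.i.d.\ seeds $(\sigma^0_i,\ell_i,g_i)$ or $(u_j,\chi_j,\hat g_j)$.

The parameters depend on the seeds, so we need a law of large numbers that is uniform in the parameters. As a function of the seed, $\sigma(t)$ is computed by a threshold network with $O((t+1)^2)$ weights. The same is true of the indicator of each event $\{\sigma(s)\le a_s,\,H(s)\le a_s'\text{ for }s\le t\}$. These classes have VC dimension polynomial in $t$~\cite{BH}. By \cite[Theorems 2.6.7 and 2.14.1]{VW}, the expected supremum over all parameters of the error in the empirical mean is at most $C(t+1)^C/\sqrt n$. This applies to these indicators, to $\sigma(t)\sigma(s)$, and to $\sigma(t)g(s)$.

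On the other side, $w(t)$ is linear in $O(t+1)$ Gaussian seeds, whose empirical covariances obey the same bound. Its coefficients are bounded because $\|w^t\|\le C$. Summing all these errors over $t$, with weights $\sqrt n(t+1)^{-C}$, defines a tight $\Theta_n$.

Gaussian integration by parts gives
\[
\sum_s\sE[\hat g(s)w(t)]e^s=\sqrt{\alpha\lambda}\sum_s\gamma_{ts}\sigma^s,\qquad \sum_s\sE[g(s)\sigma(t)]f^s=\sqrt\lambda\sum_sr_{t-1,s}w^s .
\]
This yields the bounds on $G$ and $R$, since by Lemma~\ref{lem:apriori} the changes of basis have norm at most $C\sqrt{t+1}$.

Convergence at fixed $t$ follows by induction on half-steps. Each new parameter is, up to $o(1)$, a continuous function of the earlier ones, and $M=h=0$ is preserved by symmetry. The VC classes above are Donsker, and $\sigma(s)$ is $L^2$-continuous in the parameters. So in the central limit theorem the random parameters may be replaced by their limits. The same is true for $w(s)$ by linearity. The two limits are independent because they come from independent seeds.
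\end{proof}

Call a realization \emph{regular} if the bounds of Lemma~\ref{lem:apriori} hold and $\Theta_n\le\log n$. For regular realizations the entries of $r,\gamma,G,R$ are bounded.

\begin{lemma}\label{lem:pos}
For large $n$, every regular realization has the following property. If $0\le t-s\le(\log n)^{1/3}$, then $G_{ts}$, $\gamma_{ts}$ and $\partial_sF_t(h')$, for every $h'$, are at least $-n^{-1/3}$.
\end{lemma}

\begin{proof}
Let $N_k$ be the supremum of the negative parts of $\gamma_{ts}$ and $\partial_sF_t(h')$ over $t-s\le k$ and all $h'$. Then $N_0=0$. Let $t-s=k\ge1$ and $\delta=C(N_{k-1}+T^C/\sqrt n)$. By Proposition~\ref{prop:dmft}, $G_{t's'}\ge-\delta$ for $s<s'\le t'\le t$, and $R_{t's'}\ge-\delta$ for $s\le s'<t'\le t$.

Replace these entries by their positive parts. Then $\sigma(t+1)$ is non-decreasing in $h'_s$ and $w(t)$ is non-decreasing in $\zeta(s)$, so both responses become nonnegative. The replacement changes $\sE[\sigma(t+1)\xi(s)]$ by at most $Ck^2\delta$, by the total variation bound. It changes $\gamma_{ts}$ by at most $C^k\delta$, since $\gamma_{ts}$ is a sum of at most $2^k$ products of at most $k$ such entries of $R$, times powers of $\kappa^{-1}$. By induction $N_k\le C^{k^2}T^C/\sqrt n$, which proves the lemma.
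\end{proof}

\section{Local equilibria of the sampler}\label{sec:local}

In Section~\ref{sec:entropy} we will need a slightly more general run. Fix $\theta\ge0$ and a stopping time $t_*\le T$, determined by $u$ and the iterates up to $\sigma^{t_*}$. Put $y=\theta\sigma^{t_*}+\sqrt\theta z$, with $z$ an independent standard Gaussian vector. From time $t_*$ on, use the field $H^t+y$ in place of $H^t$ in \eqref{eq:gibbs}, and count time from $t_*$. This is the Gibbs sampler for $\pi^y\propto e^{y^T\sigma}\pi$. Sections~\ref{sec:stat} and~\ref{sec:tap} apply to these runs, with constants depending on $\theta$. The original chain is the case $\theta=t_*=0$.

\subsection{Stationarity at almost all sweeps}\label{sec:stat}

\begin{lemma}\label{lem:conc}
Fix $L$, any $y$, and $J$ with $\|J\|\le C$.
\begin{enumerate}[(a)]
\item Two runs of $L$ half-steps, started at distance $\delta\le1$, can be coupled to stay at expected distance at most $C_L\delta^{2^{-L}}$.
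\item Let $F$ be a bounded function of two independent runs of $L$ half-steps from a given state, Lipschitz for $\|\cdot\|$. Then $\p(|F-\E F|>\eps)\le C\exp(-cn\eps^C)$ for $\eps<1$. The constants depend only on $L$ and the bounds on $F$ and $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using the same $\chi$ and $\ell$ in both runs gives $\|w-w'\|\le C\|\sigma-\sigma'\|$ in one half-step, and $\E\|\sigma-\sigma'\|^2\le C\|w-w'\|$ in the other. This proves (a).

By (a), the conditional expectation of $F$ given the first $k$ states is a H\"older function of the $k$th state. The conditional law of that state is Gaussian or a product measure on the cube. Under either, the $\delta$-neighborhood of a set of measure $1/2$ has measure at least $1-2e^{-cn\delta^4}$ for $\delta\le1$. So each of the $2L$ martingale increments of $F$ satisfies a bound of the stated form.
\end{proof}

The \emph{profile} $\Pi_t$ at time $t$ consists of the empirical law of $(y_i,(\sigma_i^{t+k},H_i^{t+k})_{k\in\mathbb Z})$ and the array $\sC(k,l)=\ip{w^{t+k}}{w^{t+l}}$. Iterates outside $[0,T]$ are set to zero. We write $\bE$ for expectation under the law in a profile, and $y,\sigma^k,H^k$ for its coordinates. Let $\cX$ be the set of profiles with
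\begin{equation}\label{eq:X}
|\sigma^k|\le1,\qquad \bE y^2\le C,\qquad|\sC(k,l)|\le C,\qquad \bE\Big(\sum_kc_kH^k\Big)^2\le C\sum_{k,l}c_kc_l\sC(k,l)
\end{equation}
for all finitely supported $(c_k)$. With weak convergence of laws and pointwise convergence of arrays, $\cX$ is compact and metrizable. All $\Pi_t$ lie in $\cX$ outside an event of probability $Ce^{-cn}$, which we ignore.

\begin{definition}
Write $\xi^k=\sigma^{k+1}-\tanh(H^k+y)$. The set $\cS\subset\cX$ of \emph{stationary profiles} is defined by $\sigma^k\in\{\pm1\}$ and the following conditions.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item The profile is invariant under the reflection about $\sigma^0$, which maps $(\sigma^k,w^k)$ to $(\sigma^{-k},w^{-k-1})$, and under the reflection about $w^0$, which maps it to $(\sigma^{1-k},w^{-k})$. Here $H^k$ moves with $w^k$. Hence the profile is shift invariant, and we write $\sC(k,l)=\sC(k-l)$ and $\gamma(k)=\sC(k)-\sC(k+1)$.
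\item The sequences $\sC(k)$ and $\bE[\sigma^0\sigma^k]$ are convex in $k\ge0$.
\item $\bE[\xi^0\mid y,(\sigma^k,H^k)_{k\le0}]=0$, and $\alpha\bE[\sigma^0H^k]=\kappa\sC(k)-\mathbf 1_{k=0}$ for $k\le0$.
\item Let $0\le t\le L$, and let $\Phi$ be a smooth function of $y$ and $(\sigma^k,H^k)_{0\le k\le L}$ that is bounded together with its derivatives. Then
\[
\bE[\Phi\,(H^t-H^{-t-1})]=\lambda\sum_{s=0}^L\big(\sC(s-t)-\sC(s+t+1)\big)\bE[\partial_{H^s}\Phi+\Phi\xi^s]+\lambda\sum_{s=0}^t\gamma(t-s)\bE[\Phi\,(\sigma^s-\sigma^{-s})].
\]
\end{enumerate}
\end{definition}

Reflecting (S3) gives its backward form,
\begin{equation}\label{eq:back}
\bE[\sigma^0\mid y,(H^k,\sigma^{k+1})_{k\ge0}]=\tanh(H^0+y),\qquad\alpha\bE[\sigma^0H^k]=\kappa\sC(k+1)\quad(k\ge0).
\end{equation}
For $k\ge0$ this implies the fluctuation-dissipation relations
\begin{equation}\label{eq:fdt}
\sC(k)-\frac\alpha\kappa\bE[\sigma^0H^k]=\gamma(k),\qquad \bE[\sigma^{k+1}\xi^0]=\bE[\sigma^0\sigma^k]-\bE[\sigma^0\sigma^{k+1}]=:r(k).
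\end{equation}
For an empirical profile, the left side of the first relation is $\kappa^{-1}\ip{\chi^0}{w^k}$.

\begin{proposition}\label{prop:stat}
For every $\eps>0$, the expected number of $t\le T$ with $\dist(\Pi_t,\cS)>\eps$ is bounded in $n$.
\end{proposition}

\begin{proof}
The set $\cS$ is defined by countably many conditions $F=0$ or $F\ge0$. Each $F$ is continuous on $\cX$ and is a locally Lipschitz function of finitely many iterates; we truncate it outside the typical norm bounds. We write the conditions in the following forms.
\begin{itemize}
\item For (S1), $F$ is odd under one of the two reflections.
\item For (S2), $F=\ip f{\tilde f}$, where $f=w^k-w^{k+1}$ or $f=\sigma^k-\sigma^{k+1}$ lies on the future side of one of the reflections, and $\tilde f$ is its mirror image. Given (S1), these are all the second differences.
\item For (S4), the coefficients are $\ip{w^s}{w^t-w^{-t-1}}$ and $\kappa^{-1}\ip{\chi^s}{w^t}$. By \eqref{eq:fdt}, these are the stated ones given (S1) and (S3).
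\end{itemize}
Each condition has a center. It is the center of the reflection for (S1) and (S2), $w^0$ for the first part of (S3), and $\sigma^0$ otherwise. By compactness, it suffices to bound the expected number of times at which a single condition fails by more than a given $\eps$.

\emph{Step 1: comparison with a fork.} Let $(X_k)$ be the chain indexed by half-steps. Let $\mathcal D_k$ be the relative entropy of the law of $X_k$ given $(J,y)$ with respect to $\pi^y$. Then $\mathcal D_0\le\max_\sigma\log(1/\pi^y(\sigma))\le Cn$. Suppose $F$ involves at most $L'$ half-steps on either side of its center. To form the \emph{fork} at $X_k$, run the sampler twice from $X_k$, independently, and use the second run, reversed, in place of $X_{k-L'},\dots,X_{k-1}$.

Let $\phi_k$ be the density of the law of $X_k$ with respect to $\pi^y$. By reversibility, the true window and the fork have densities $\phi_{k-L'}(X_{k-L'})$ and $\phi_k(X_k)$ with respect to the stationary path measure. So the relative entropy of the first with respect to the second is $\mathcal D_{k-L'}-\mathcal D_k$. Let $\bar F_k$ be the mean of $F$ in the fork given $(J,y,X_k)$. By Lemma~\ref{lem:conc}(b) and the entropy inequality, the true window satisfies
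\[
\p\big(|F-\bar F_k|>\eps/2\ \big|\ J,y\big)\le C(\mathcal D_{k-L'}-\mathcal D_k+1)/n .
\]
The sum over $k\le2T$ is bounded. By Lemma~\ref{lem:conc}(b) again, it remains to show that each condition holds in the fork up to $o(1)$, with probability $1-O(n^{-c})$.

\emph{Step 2: the first three conditions.} The two branches are conditionally i.i.d. So an odd $F$ has mean zero, and $\ip f{\tilde f}$ has mean $\|\E f\|^2\ge0$. Condition (S3) holds because $\xi^0$, or $\chi^0$, has independent centered coordinates given the center and the second branch.

\emph{Step 3: condition (S4).} Condition on $u$, $y$, the iterates before the fork, and both branches. Then $J$ has density proportional to $e^{-V}$, where
\[
V=\frac d{2\lambda}\Big\|J-\frac\lambda dxu^T\Big\|_F^2+\sum_{\sigma\to w}\frac{|\kappa w-J^T\sigma|^2}{2\kappa}+\sum_{w\to\sigma}\sum_i\big(\log\cosh((Jw)_i+y_i)-\sigma_i(Jw)_i\big).
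\]
The sums run over all half-steps taken, and $y$ is omitted in those before $t_*$. Let $f=w^t-w^{-t-1}$. Apply $\Phi$ coordinatewise, and consider the vector field $U(J)=\frac\lambda{nd}\Phi f^T$. Integrating by parts twice gives
\[
\E(U\cdot\nabla V-\operatorname{div}U)^2=\E\big[\nabla^2V(U,U)+\operatorname{Tr}(\nabla U)^2\big]\le CT/n .
\]
Indeed, $\nabla^2V\preceq CTn$ and $\|U\|_F^2\le C/n^2$, while $\nabla U$ is block diagonal with $n$ blocks of rank one and norm at most $C/n$. Writing out the left side, we get, with probability $1-O(n^{-c})$,
\[
\ip\Phi{Jf}=\lambda\ip\Phi x\ip uf+\frac\lambda\kappa\sum_{\sigma\to w}\ip\Phi\sigma\ip\chi f+\lambda\sum_{w\to\sigma}\ip\Phi\xi\ip wf+\lambda\sum_{s=0}^L\ip{\partial_{H^s}\Phi}{x}\ip{w^s}f+o(1).
\]
Here $\chi$ and $\xi$ are the noises of the half-step in question.

If a vector $e$ of bounded norm is determined before the branches are drawn, then $\ip ef$ has conditional mean zero, and is $O(n^{-c})$ by Lemma~\ref{lem:conc}(b). This removes the term with $u$ and all $O(T)$ half-steps before the fork. The terms $\ip\Phi\xi$ are $O(n^{-c})$ for the second branch, and for the first branch after time $L$, since $\Phi$ does not depend on those steps. For the same reason, $\ip\chi f=O(n^{-c})$ except for $\chi^0,\dots,\chi^t$ and their mirror images. For these it equals $\ip{\chi^s}{w^t}+o(1)$ and $-\ip{\chi^s}{w^t}+o(1)$ respectively, by symmetry and Lemma~\ref{lem:conc}(b). What remains is (S4).
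\end{proof}

\subsection{The TAP equations}\label{sec:tap}
Fix a profile in $\cS$. Let $m$ and $\bar H$ be the ergodic averages of $\sigma^k$ and $H^k$. They are measurable with respect to both the remote past and the remote future. A bounded convex sequence is non-increasing, so (S2) gives $\gamma(k),r(k)\ge0$. Define
\[
q=\bE m^2=1-\sum_{k\ge0}r(k),\qquad b=\sum_{k\ge0}\gamma(k),\qquad A=\bar H-\lambda bm .
\]
By (S3) and \eqref{eq:back}, $\gamma(0)=1/\kappa$, so $b>0$. We call $A$ the cavity field.

\begin{lemma}\label{lem:tap}
Given $(y,m,\bar H,\sigma^0)$, the field $H^0$ has law $\cN(A+\lambda b\sigma^0,\lambda b)$. Moreover
\[
m=\tanh(A+y),\qquad b=\frac1{1+\alpha\lambda q}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth and compactly supported. Apply (S4) to $\varphi(y,m_L,\bar H_L,\sigma^t,H^t)$, where $m_L$ and $\bar H_L$ are averages over $[0,L]$, and let $L\to\infty$. The coefficients $\sC(s-t)-\sC(s+t+1)$ are summable in $s$. So (S4) holds for $\Phi=\varphi(y,m,\bar H,\sigma^t,H^t)$, with only the derivative $\Phi'$ in the last argument. By (S3), $\bE[\Phi\xi^s]=0$ for $s\ge t$. By \eqref{eq:back}, $\bE[\Phi\xi^s]=\bE[\Phi(\sigma^{s+1}-\sigma^s)]$ for $s<t$.

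Shift time so that $\Phi=\varphi(y,m,\bar H,\sigma^0,H^0)$. Put $a_k=\bE[\Phi\sigma^{-k}]$ and $c_k=\sC(k)-\sC(2t+1-k)$. The identity becomes
\begin{align*}
\lambda^{-1}\bE[\Phi\,(H^0-H^{-2t-1})]&=c_0\bE\Phi'+\sum_{k=1}^tc_k(a_{k-1}-a_k)+\sum_{k=0}^t\gamma(k)(a_k-a_{2t-k})\\
&=c_0(\bE\Phi'+a_0)-\sum_{k=0}^{2t}\gamma(k)a_{2t-k}.
\end{align*}
The second line is a summation by parts, using $c_k-c_{k+1}=\gamma(k)+\gamma(2t-k)$ and $c_t=\gamma(t)$.

Since $\bE[\sigma^0\sigma^k]$ converges, $\sigma^{-k}\to m$ weakly in $L^2$, and so $a_k\to\bE[\Phi m]$. Since $\sC(k)$ converges, \eqref{eq:X} shows that the averages of $H^k$ over odd times also converge to $\bar H$. Taking Ces\`aro means in $t$ gives
\[
\bE[\Phi\,(H^0-A-\lambda b\sigma^0)]=\lambda b\,\bE\Phi'.
\]
This is Stein's characterization of the stated conditional law.

Given $(y,m,\bar H)$, the mean of $\sigma^0$ is $m$. Bayes' rule and \eqref{eq:back} now give
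\[
(1+m)\,e^{2(H^0-A)}=(1-m)\,e^{2(H^0+y)},
\]
that is, $m=\tanh(A+y)$. Finally, by \eqref{eq:back},
\[
\kappa b-1=\kappa(\sC(1)-\sC(\infty))=\alpha\bE[\sigma^0(H^0-\bar H)]=\alpha\lambda b(1-q).\qedhere
\]
\end{proof}

\subsection{Stable states have Gaussian cavity fields}
We return to the original chain. A profile in $\cS$ is \emph{reachable} if it is a limit of profiles $\Pi_{t_n}$ of regular realizations, along some sequence $n\to\infty$. Along such a sequence, Proposition~\ref{prop:dmft} and \eqref{eq:fdt} give
\begin{equation}\label{eq:resp}
r_{t_n+i,\,t_n+i-k}\to r(k),\qquad\gamma_{t_n+i,\,t_n+i-k}\to\gamma(k)
\end{equation}
for all fixed $i$ and $k\ge0$. For a reachable profile define
\[
M=\bE m,\qquad\Lambda=\alpha\lambda^2b(1-q),\qquad\Xi=\alpha\lambda^2b^2\,\bE\sech^4A .
\]
The number $\Lambda$ is the factor by which the state amplifies a small constant overlap. The inequality $\Xi<1$ is the strict de Almeida--Thouless stability condition. Since $\bE\sech^2A=1-q$, we have $\Xi\le b\Lambda$.

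\begin{proposition}\label{prop:rs}
If a reachable profile has $\Xi<1$, then $A\sim\cN\big(\alpha\lambda^2bM,\ \alpha\lambda^2b^2(q+\alpha\lambda M^2)\big)$.
\end{proposition}

\begin{proof}
We work with the effective process. Write $\approx$ for equality up to an error that vanishes as $n\to\infty$ and then $L\to\infty$, in $L^2$ for random variables. For linear combinations $f=\sum c_sw(s)$ and $e=\sum c_s\sigma(s)$, put $\eta[f]=\sum c_s\eta(s)$ and $\zeta[e]=\sum c_s\zeta(s)$. All coefficients below are bounded, so the errors in Proposition~\ref{prop:dmft} remain negligible when summed over times.

Let $\sm,\sa,\bar h,\tilde S,\tilde U$ be the averages over $t_n\le t<t_n+L$ of $\sigma(t)$, $w(t)$, $h_t$, $\sum_sG_{ts}\sigma(s)$ and $\sum_sR_{ts}w(s)$. Define the long-term memory terms
\[
S=\tilde S-\lambda b\,\sm,\qquad U=\tilde U-\alpha\lambda(1-q)\,\sa,
\]
and let $\sA=\bar h+\eta[\sa]+S$. Then $(\sm,\sA)$ converges in law to $(m,A)$. By \eqref{eq:eff} and Lemma~\ref{lem:tap},
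\begin{equation}\label{eq:tapeff}
\sm\approx\tanh\sA,\qquad\sa\approx b\,(\alpha\lambda M\su+\zeta[\sm]+U).
\end{equation}
It suffices to show that $S\approx0$ and $U\approx0$. Indeed, $\sA$ is then asymptotically Gaussian, with mean $\bar h\approx\lambda\sE[\su\sa]\approx\alpha\lambda^2bM$ and variance $\lambda\sE\sa^2\approx\lambda b^2(\alpha^2\lambda^2M^2+\alpha\lambda q)$.

\emph{Step 1: correlated copies.} Fix $\rho\in[0,1]$. We build three exchangeable copies of the effective process, distinguished by primes. They share $\sigma(0),\ell,\su,\chi$. The Gaussian noises of distinct copies have cross-covariances $\lambda\rho Q^w$ and $\alpha\lambda\rho Q^\sigma$, where
\[
Q^\sigma_{st}=C^\sigma_{st}-(1-n^{-1/4})\,\sE[\sigma(s)(\sigma(t)-\sigma'(t))]
\]
and $Q^w$ is defined in the same way from $w$. This definition is recursive. The matrix $Q^\sigma$ up to time $t$ determines $Q^w$ up to time $t$, which determines $Q^\sigma$ up to time $t+1$.

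The recursion makes sense because $0\preceq Q\preceq C$ at each stage. To see this, suppose it holds at one stage. The copies built from it are then conditionally i.i.d., so $0\preceq\sE[\sigma\sigma'^T]\preceq\sE[\sigma\sigma^T]$. Also $(1-n^{-1/4})\sE[\sigma\sigma^T]\preceq C^\sigma$, by Lemma~\ref{lem:apriori} and Proposition~\ref{prop:dmft}. This gives $0\preceq Q^\sigma\preceq C^\sigma$ at the next stage, and the same argument applies to $w$. The joint law is continuous in $\rho$, and the copies coincide when $\rho=1$. The entries of $Q^\sigma$ and $Q^w$ are within $Cn^{-1/4}$ of the cross-moments of the copies.

Write $\eps=1-\rho$ and $\Delta X=X-X'$. Define the positive semidefinite forms
\[
(X,Z)=\tfrac12\sE[\Delta X\Delta Z],\qquad[X,Z]=\sE[XZ]-\rho\,\sE[XZ']=\eps\,\sE[XZ]+\rho\,(X,Z).
\]
By construction,
\begin{equation}\label{eq:iso}
(\eta[f_1],\eta[f_2])\approx\lambda[f_1,f_2],\qquad(\zeta[e_1],\zeta[e_2])\approx\alpha\lambda[e_1,e_2].
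\end{equation}
Gaussian integration by parts and the bounds on $G$ in Proposition~\ref{prop:dmft} give $\sE[\sa\,\zeta[e]]\approx\alpha\sE[\tilde Se]$ and $\sE[\sa\,\zeta[e]']\approx\alpha\rho\,\sE[\tilde Se']$. The bounds on $R$ give $\alpha\sE[\sm\,\eta[f]]\approx\sE[\tilde Uf]$ and $\alpha\sE[\sm\,\eta[f]']\approx\rho\,\sE[\tilde Uf']$. Taking $e=\tilde S$ and $f=\tilde U$ shows that $S$ and $U$ are bounded in $L^2$. Subtracting, we obtain
\begin{equation}\label{eq:adj}
\alpha[\tilde S,e]\approx(\sa,\zeta[e]),\qquad[\tilde U,f]\approx\alpha(\sm,\eta[f]).
\end{equation}
All these errors are uniform in $\rho$.

\emph{Step 2: linearization.} Fix a small $\delta>0$. By continuity we can choose $\rho$, depending on $n$ and $L$, such that
\begin{equation}\label{eq:delta}
\eps+(\sA,\sA)+(\sa,\sa)=\delta .
\end{equation}
From now on we take $n\to\infty$, then $L\to\infty$, then $\delta\to0$. By \eqref{eq:tapeff} and \eqref{eq:iso}, both forms are $O(\delta)$ on each of $\sm,\sa,S,U$.

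We have $\Delta\sm\approx v\,\Delta\sA$, where $v\in[0,1]$ is the difference quotient of $\tanh$ between $\sA$ and $\sA'$. Using the third copy, $\sE(v-\sech^2\sA'')^2=O(\delta)$. The Gaussian process $\Delta\eta$ is uncorrelated with $\eta''$, so it is independent of $\sA''$. Hence, for $N_1,N_2\in\{\Delta\eta[\sa],\Delta\eta[U]\}$ and $k=1,2$,
\begin{equation}\label{eq:dec}
\sE[v^kN_1N_2]=\bE[\sech^{2k}A]\;\sE[N_1N_2]+o(\delta).
\end{equation}

Substitute \eqref{eq:tapeff} into \eqref{eq:adj}, with $e=S$ and $f=U$. By \eqref{eq:iso} and \eqref{eq:dec}, the contributions of $\zeta[\sm]$ and $\eta[\sa]$ cancel those of $\tilde S-S$ and $\tilde U-U$. This leaves
\[
[S,S]=\frac b\alpha(U,\zeta[S])+o(\delta),\qquad[U,U]=\frac\alpha2\,\sE[v\,\Delta S\,\Delta\eta[U]]+o(\delta).
\]
Let $\beta=\bE\sech^4A$. By Cauchy--Schwarz, \eqref{eq:iso} and \eqref{eq:dec},
\[
[S,S]\le\frac{\lambda b^2}\alpha[U,U]+o(\delta),\qquad[U,U]\le\alpha^2\lambda\beta\,[S,S]+o(\delta).
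\]
The product of the two constants is $\Xi<1$. Therefore $[S,S]$ and $[U,U]$ are $o(\delta)$.

\emph{Step 3: conclusion.} Now \eqref{eq:tapeff}, \eqref{eq:iso} and \eqref{eq:dec} give, up to errors $o(\delta)$,
\[
(\sA,\sA)=\lambda[\sa,\sa],\qquad(\sm,\sm)=\lambda\beta[\sa,\sa],\qquad(\sa,\sa)=\alpha\lambda b^2[\sm,\sm].
\]
Since $[X,X]\le(X,X)+\eps\sE X^2$, it follows that $(1-\Xi)(\sa,\sa)\le C\eps+o(\delta)$. Then \eqref{eq:delta} forces $\eps\ge c\delta$. But $\eps\,\sE[S^2+U^2]\le[S,S]+[U,U]=o(\delta)$, and $\sE[S^2+U^2]$ does not depend on $\delta$. So $S\approx0$ and $U\approx0$.
\end{proof}

We call a profile \emph{equilibrated} if $\sigma^0H^0\sim\cN(\lambda,\lambda)$. This is the limiting empirical law of $x_i(Ju)_i$.

\begin{corollary}\label{cor:class}
Consider a reachable profile.
\begin{enumerate}[(a)]
\item If $M\ne0$ and $\Xi<1$, then $|M|=q=q_*$ and the profile is equilibrated.
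\item If $\alpha\lambda^2>1$ and $M=0$, then $\Lambda>1$.
\item If $\alpha\lambda^2\le1$, then the profile is equilibrated.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) By symmetry take $M>0$. By Proposition~\ref{prop:rs}, the ratio of the mean of $A$ to its variance is
\[
k=\frac{M(1+\alpha\lambda q)}{q+\alpha\lambda M^2}.
\]
Comparing the density of $A$ at opposite points gives $M=\bE[\tanh A\tanh kA]$. If $k>1$, concavity of $\tanh$ on $[0,\infty)$ gives $q<M<kq$. But $q<M$ implies $k<M/q$, a contradiction. The case $k<1$ is excluded by reversing all the inequalities. So $k=1$ and $M=q$. Hence $A\sim\cN(a,a)$ with $a=\alpha\lambda^2bq=\lambda(1-b)$, and $q=\psi(a)$ is the positive solution of \eqref{eq:fp} with $\theta=0$. Since $\bE[\sigma^0\mid A]=\tanh A$, also $\sigma^0A\sim\cN(a,a)$. By Lemma~\ref{lem:tap}, $\sigma^0H^0$ is the sum of $\sigma^0A$ and an independent $\cN(\lambda b,\lambda b)$.

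For (b) and (c), we first note that $M=0$ and $q>0$ force $\Xi\ge1$. Otherwise $A\sim\cN(0,\alpha\lambda^2b^2q)$, and the Gaussian Poincar\'e inequality would give $q=\operatorname{Var}(\tanh A)\le\Xi q<q$.

(b) If $q=0$ then $\Lambda=\alpha\lambda^2>1$. If $q>0$ then $b<1$, so $\Lambda\ge\Xi/b>1$.

(c) Suppose $q>0$. Then $\Xi<1$, so $M\neq0$, and (a) gives $q=q_*=0$, a contradiction. Hence $q=0$, $A=0$ and $b=1$, and Lemma~\ref{lem:tap} gives the claim.
\end{proof}

\section{Reaching the equilibrium state above the threshold}\label{sec:escape}

Fix $\eps>0$. By Propositions~\ref{prop:dmft} and~\ref{prop:stat}, there are constants $N_0,N_1,\dots$ and events $\cG_n$ of probability at least $1-\eps-o(1)$ with the following properties. On $\cG_n$ the realization is regular, $\Theta_n\le N_0$, and for each $j\ge1$ at most $N_j$ times $t\le T$ have $\dist(\Pi_t,\cS)>1/j$.

In the rest of this section $\alpha\lambda^2>1$. The constants $c,C$ may depend on $\eps$.

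\subsection{Obtaining correlation with the spike}
Let $\tilde r_{ts}=\int_0^1\partial_sF_t(ah)\,da$. Since $F_t(0)=0$ and $\sE[\su w(t)]=\alpha\lambda\sum_s\gamma_{ts}M_s$,
\begin{equation}\label{eq:lin0}
M_{t+1}=\sum_{s\le t}\tilde r_{ts}h_s+e^\sigma_{t+1},\qquad h_t=\alpha\lambda^2\sum_{s\le t}\gamma_{ts}M_s+e^w_t .
\end{equation}
Here $e^\sigma$ and $e^w$ are the first two errors in Proposition~\ref{prop:dmft}. Combining the two equations,
\begin{equation}\label{eq:lin}
M_t=\sum_{s<t}K_{ts}M_s+e_t,\qquad K_{ts}=\alpha\lambda^2\sum_{k=s}^{t-1}\tilde r_{t-1,k}\gamma_{ks},\qquad e_t=e_t^\sigma+\sum_{k<t}\tilde r_{t-1,k}e_k^w .
\end{equation}
For regular realizations, $|K_{ts}|\le C(t-s)$ and $|e_t|\le C\Theta_n(t+1)^C/\sqrt n$. In particular,
\begin{equation}\label{eq:slow}
|M_t|+|h_t|\le C^{t+1}n^{-1/3},\qquad\text{with } C=C(\alpha,\lambda).
\end{equation}
By Lemma~\ref{lem:pos}, $K_{ts}\ge-n^{-1/4}$ when $t-s\le(\log n)^{1/3}$. Let $K^+$ be the positive part of $K$.

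\begin{lemma}\label{lem:gain}
There is an integer $j=j(\alpha,\lambda)\ge2$ such that for large $n$, every regular realization and every $j\le t\le T$,
\[
\dist(\Pi_t,\cS)\le\frac1j\quad\text{and}\quad\sum_{s<t}|h_s|\le\frac1j\qquad\text{imply}\qquad\sum_{k=1}^jK^+_{t,t-k}\ge1+\frac1j .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $j,n\to\infty$, and we may assume that their profiles converge. The limit is reachable, and it has $M=0$ by \eqref{eq:lin0}. The bound on the second derivatives of $F_{t-1}$ gives $|\tilde r_{t-1,s}-r_{t-1,s}|\le2/j$. So by \eqref{eq:resp},
\[
K_{t,t-k}\to\alpha\lambda^2\sum_{i=0}^{k-1}r(i)\gamma(k-1-i).
\]
These limits sum over $k\ge1$ to $\Lambda$. Fatou's lemma gives $\Lambda\le1$, contradicting Corollary~\ref{cor:class}(b).
\end{proof}

With this $j$, define
\[
\omega=\frac1j\log\Big(1+\frac1j\Big),\qquad\tau=\min\Big\{t:\sum_{s\le t}|h_s|>\frac1j\Big\}\wedge\lfloor T/2\rfloor .
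\]
Neither depends on $\eps$. By \eqref{eq:slow}, $\tau\to\infty$ along regular realizations.

\begin{proposition}\label{prop:escape}
There are events $\cG_n'\subset\cG_n$ of probability at least $1-2\eps-o(1)$ on which
\[
\tau\le\frac{\log n}{2\omega}+C,\qquad|M_\tau|\ge c,\qquad|M_s|\le Ce^{-\omega(\tau-s)}\quad(s\le\tau),
\]
and $M_s$ has the sign of $M_\tau$ for $C\le s\le\tau$.
\end{proposition}

\begin{proof}
We work on $\cG_n$ and consider times $t\le\tau$.

\emph{Step 1: a growing positive solution.} Let $\Gamma_0=1$ and $\Gamma_t=\sum_{s<t}K^+_{ts}\Gamma_s$. The derivative $\partial_{t-1}F_{t-1}(ah)$ is the mean of $\sech^2H(t-1)$ in the process with fields $ah$. It is at least $c$, because $\|H^{t-1}\|\le C$ and replacing $h$ by $ah$ costs at most $1/2$ in total variation. Since $\gamma_{t-1,t-1}=1/\kappa$, we get $K_{t,t-1}\ge c$.

Consider $V_t=\min_{t-j<s\le t}\Gamma_s$. At all but $N_j+j$ times, Lemma~\ref{lem:gain} gives $\Gamma_t\ge(1+1/j)V_{t-1}$. Such a time does not decrease $V$, and $j$ consecutive ones multiply it by at least $1+1/j$. Any other time multiplies it by at least $c$. As $V_{s+j-1}\ge c^j\Gamma_s$, we conclude that
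\begin{equation}\label{eq:growth}
\Gamma_t\ge c\,e^{\omega(t-s)}\Gamma_s\qquad(s\le t\le\tau).
\end{equation}
It follows that $\Gamma_t\le C\Gamma_{t-1}$. Hence $P_{ts}=K^+_{ts}\Gamma_s/\Gamma_t$ is the transition matrix of a decreasing random walk, with
\begin{equation}\label{eq:walk}
P_{t,t-1}\ge c,\qquad P_{ts}\le C(t-s)e^{-\omega(t-s)} .
\end{equation}

\emph{Step 2: the overlap follows this solution.} Put $Z_t=\sqrt nM_t/\Gamma_t$. By \eqref{eq:lin}, \eqref{eq:growth} and the lower bound on $K$,
\[
Z_t=\sum_{s<t}P_{ts}Z_s+\epsilon_t,\qquad|\epsilon_t|\le C(t+1)^Ce^{-\omega t}+e^{-c(\log n)^{1/3}}\max_{s<t}|Z_s| .
\]
Thus $\max_t|Z_t|\le C$, and $\sum_{t\ge t_1}|\epsilon_t|\to0$ as $n\to\infty$ and then $t_1\to\infty$.

Run two independent walks from any $t,t'\ge2t_1$. We claim that they have a common point above $t_1$ with probability tending to one as $t_1\to\infty$, uniformly in $t$ and $t'$. By \eqref{eq:walk}, the overshoot of a walk below any given level has uniformly exponential tails. So with probability at least $1/2$, both walks land within a bounded distance of that level. The higher one then reaches the position of the lower one by unit steps with probability at least $c$. The interval $[t_1,2t_1]$ contains arbitrarily many widely spaced levels at which to try this, which proves the claim.

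Let the two walks coincide after their first common point. Expanding $Z_t$ and $Z_{t'}$ along them until they pass below $t_1$ shows that
\[
\max_{2t_1\le t\le\tau}|Z_t-Z_{2t_1}|\to0\qquad\text{as $n\to\infty$ and then $t_1\to\infty$, uniformly on }\cG_n .
\]

\emph{Step 3: the amplitude is not small.} Fix $t$. Solving \eqref{eq:lin} gives $M_t=\sum_{s\le t}B_{ts}e_s$, where $B=(I-K)^{-1}$. By Proposition~\ref{prop:dmft}, the $B_{ts}$ converge to constants. The limit of $K$ is nonnegative, so $B_{t0}$ and $\Gamma_t$ have the same limit. The same proposition shows that $\sqrt nM_t$ is asymptotically centered Gaussian, with variance at least
\[
\lim\Big\|\sum_{s\le t}B_{ts}\sigma^s\Big\|^2\ge c\,\lim B_{t0}^2 .
\]
The inequality is Lemma~\ref{lem:apriori}, so this $c$ does not depend on $t$. Hence there is $a>0$ such that $\p(|Z_t|\le2a)\le\eps+o(1)$ for every fixed $t$.

Choose $t_1$ so large that the maximum in Step 2 is at most $a$, and let $\cG_n'=\cG_n\cap\{|Z_{2t_1}|>2a\}$. On this event, $Z_t$ has constant sign and $a\le|Z_t|\le C$ for $2t_1\le t\le\tau$. Since $|M_\tau|\le1$, \eqref{eq:growth} gives the bound on $\tau$, and it also gives $|M_s|\le Ce^{-\omega(\tau-s)}|M_\tau|$. Finally, \eqref{eq:lin0} yields $1/j<\sum_{s\le\tau}|h_s|\le C|M_\tau|+o(1)$.
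\end{proof}

\subsection{Retaining correlation and excluding glassy states}
Take any sequence of realizations in $\cG_n'$, with $n\to\infty$. By symmetry assume $M_\tau>0$. Count time from $\tau$, and pass to a subsequence along which $\Pi_{\tau+t}$, $M_{\tau+t}$, $h_{\tau+t}$, $r_{\tau+t,\tau+s}$ and $\gamma_{\tau+t,\tau+s}$ converge for all integers $s\le t$. In this subsection, $\Pi_t,M_t,h_t,r_{ts},\gamma_{ts}$ denote these limits.

Lemma~\ref{lem:pos} gives $r,\gamma\ge0$. By Proposition~\ref{prop:escape} and \eqref{eq:lin0},
\begin{equation}\label{eq:h}
h_t=\alpha\lambda^2\sum_{s\le t}\gamma_{ts}M_s,\qquad M_s\ge0\ \text{ for } s\le0,\qquad M_0>0 .
\end{equation}
Before the limit is taken, the fields at times earlier than $\tau-L$ have total size at most $Ce^{-\omega L}+o(1)$. They therefore have a negligible effect on the effective process. This is why positivity at bounded time lags is all that we need.

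Suppose that $h_s\ge0$ for all $s\le t$, and let $0\le k_s\le h_s$ be finitely supported. Before the limit, write
\[
2F_t(h)=[F_t(h)-F_t(h-2k)]+[F_t(h-2k)-F_t(-h)].
\]
The second bracket is asymptotically nonnegative by Lemma~\ref{lem:pos}. Expanding the first gives
\begin{equation}\label{eq:chord}
M_{t+1}\ge\sum_{s\le t}r_{ts}k_s-2\Big(\sum_{s\le t}k_s\Big)^2 .
\end{equation}
Since $r_{tt}>0$, induction using \eqref{eq:h} and \eqref{eq:chord} shows that $M_t,h_t>0$ for all $t\ge0$.

Let $\Omega$ be the set of limit points of $\Pi_t$ as $t\to\infty$. By the definition of $\cG_n$ and a diagonal argument, every profile in $\Omega$ is reachable.

\begin{lemma}\label{lem:pair}
For each profile in $\Omega$, there is a coupling of $A^+\overset{d}{=}A$ and $A^-\overset{d}{=}-A$ such that almost surely
\[
A^+-A^-\ge2\alpha\lambda^2bM .
\]
\end{lemma}

\begin{proof}
At finite $n$, let $(\sigma^+,H^+)$ be the effective process. Let $(\sigma^-,H^-)$ be driven by the same noise, with the sign of the field $h$ reversed from time $\tau-L$ on. From that time on, its law is within $Ce^{-\omega L}+o(1)$ in total variation of the law of $-(\sigma^+,H^+)$. Counting time from $\tau$, we have for fixed $t\ge-L$
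\[
H^+(t)-H^-(t)=2h_t+\lambda\sum_{-L<s\le t}\gamma_{ts}\big(\sigma^+(s)-\sigma^-(s)\big)+o(1).
\]
All coefficients are nonnegative, and $\ell(t)$ has a bounded density. By induction, $\sigma^+\ge\sigma^-$ on any fixed time window with probability $1-o(1)$.

Take weak limits as $n\to\infty$, then as $L\to\infty$, and then along the times at which $\Pi_t$ approaches the given profile. By \eqref{eq:h} and Fatou's lemma, $\liminf h_t\ge\alpha\lambda^2bM$ along these times and their shifts. We obtain a coupling of the profile with its negative in which, for all $k$,
\[
H^{k,+}-H^{k,-}\ge2\alpha\lambda^2bM+\lambda\sum_{i\ge0}\gamma(i)\big(\sigma^{k-i,+}-\sigma^{k-i,-}\big).
\]
Averaging over $k$ gives $\bar H^+-\bar H^-\ge2\alpha\lambda^2bM+\lambda b(m^+-m^-)$, which is the claim.
\end{proof}

\begin{lemma}\label{lem:stable}
Assume \eqref{eq:cond}. Then every profile in $\Omega$ with $M>0$ has $\Xi<1$.
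\end{lemma}

\begin{proof}
Write $a=\alpha\lambda^2=(p^2+1)/2$ and $q_1=(a-1)/p^2<1/2$. Recall that $\Xi\le ab^2(1-q)$.

Suppose first that $q\ge q_1$. Since $1-q_1=a/p^2$,
\[
\Xi\le\frac{a(1-q_1)}{(1+\alpha\lambda q_1)^2}=\Big(\frac{ap}{p^2+\alpha\lambda(a-1)}\Big)^2 .
\]
This is less than one exactly when $\alpha\lambda(p^2-1)>p(p-1)^2$, which is \eqref{eq:cond}.

Now suppose that $q<q_1$, or equivalently $1-q<a(1-2q)$. Let $m^\pm=\tanh A^\pm$ in the coupling of Lemma~\ref{lem:pair}. The subtraction formula for $\tanh$ gives
\[
m^+-m^-\ge\tanh(2abM)\,(1-m^+m^-).
\]
Also $\bE[m^+-m^-]=2M$, and $\bE[1-m^+m^-]=1-q+\frac12\bE(m^+-m^-)^2\ge1-q+2M^2$. Therefore $\tanh(2abM)\le2M/(1-q+2M^2)$. Since
\[
(1-q+2M^2)^2-4M^2=1-2q+(q-2M^2)^2\ge1-2q,
\]
we get $2abM\le\sinh(2abM)\le2M/\sqrt{1-2q}$. Dividing by $M>0$ yields $a^2b^2(1-2q)\le1$. Hence
\[
\Xi\le ab^2(1-q)<a^2b^2(1-2q)\le1.\qedhere
\]
\end{proof}

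\begin{proposition}\label{prop:conv}
Assume \eqref{eq:cond}. Then every profile in $\Omega$ is equilibrated.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:stable} and Corollary~\ref{cor:class}(a), each profile in $\Omega$ either has $M=0$, or has $M=q_*$ and is equilibrated. The profiles in $\Omega$ are shift invariant, so $M_{t+1}-M_t\to0$. Hence $M_t$ converges to $0$ or to $q_*$, and we must exclude the first case.

If $M_t\to0$, then $\Lambda>1$ on all of $\Omega$ by Corollary~\ref{cor:class}(b). By compactness, there are $L$ and $c>0$ such that for all large $t$,
\[
\alpha\lambda^2\sum_{i,l=0}^Lr_{t,t-i}\,\gamma_{t-i,t-i-l}\ge1+c .
\]
Let $V_t=\min_{t-2L\le s\le t}M_s>0$. For $0\le i\le L$ put $k_{t-i}=\alpha\lambda^2V_t\sum_{l=0}^L\gamma_{t-i,t-i-l}$, which is at most $h_{t-i}$ by \eqref{eq:h}. Then \eqref{eq:chord} gives $M_{t+1}\ge(1+c)V_t-CV_t^2\ge V_t$ for large $t$. So $V_t$ is eventually non-decreasing, which contradicts $M_t\to0$.
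\end{proof}

\section{Convergence in relative entropy}\label{sec:entropy}

Let $\sigma$ be a random configuration with law $\nu$ given $J$. Let $y=\theta\sigma+\sqrt\theta z$, and define $\mmse_\nu(\theta)=1-\E\|\E[\sigma\mid J,y]\|^2$. This is non-increasing in $\theta$ and at most $1-\psi(\theta)$, which is integrable. The I-MMSE formula~\cite{GSV} expresses the Shannon entropy $\cH$ as
\begin{equation}\label{eq:immse}
\frac1n\E\cH(\nu)=\frac12\int_0^\infty\mmse_\nu(\theta)\,d\theta .
\end{equation}
Since $\pi(\sigma)\propto\exp(|J^T\sigma|^2/2\kappa)$ and $\E|J^Tx|^2=\lambda\kappa n$,
\begin{equation}\label{eq:kl}
\E\KL(\nu\|\pi)=\E\cH(\pi)-\E\cH(\nu)+\frac{\lambda n}2-\frac{\E|J^T\sigma|^2}{2\kappa}.
\end{equation}

We need one fact about the posterior. It follows from known results on AMP, as explained in Appendix~\ref{app}. In this statement $x$ is uniformly random.

\begin{lemma}\label{lem:amp}
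Let $\theta\ge0$, $\eps>0$ and $y=\theta x+\sqrt\theta z$. There is an estimator $\mu(J,y)\in[-1,1]^n$ such that, with probability $1-Ce^{-cn}$, both $\|\mu\|^2$ and $\ip\mu x$ are within $\eps$ of $q(\theta)$. When $\theta=0$, replace $\ip\mu x$ by its absolute value.
\end{lemma}

Thus $\limsup\mmse_\pi(\theta)\le1-q(\theta)$ for $\theta>0$, and by \eqref{eq:immse},
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\frac1n\E\cH(\pi)\le\cH_*:=\frac12\int_0^\infty(1-q(\theta))\,d\theta .
\end{equation}
None of the terms in \eqref{eq:kl} changes under a sign change of rows and labels. So in the next subsection we may still take $x=(1,\dots,1)$.

\subsection{The local fields determine the entropy}

\begin{proposition}\label{prop:rigid}
Let $t_*=t_*(n)\le T$ be stopping times as in Section~\ref{sec:local}. Let $\nu$ and $\hat\nu$ be the laws of $\sigma^{t_*}$ and $w^{t_*}$ given $J$. Suppose that along some sequence $n\to\infty$:
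\begin{enumerate}[(i)]
\item the empirical law of $\sigma_i^{t_*}H_i^{t_*}$ converges to $\cN(\lambda,\lambda)$ in probability;
\item $\E[\KL(\nu\|\pi)-\KL(\hat\nu\|\pi)]=o(n)$.
\end{enumerate}
Then $\E\KL(\nu\|\pi)=o(n)$ and $\E\cH(\pi)/n\to\cH_*$ along this sequence.
\end{proposition}

\begin{proof}
By (i) and the bound on the second moments of the fields, $\E|J^T\sigma^{t_*}|^2/(\kappa n)=\E\ip{\sigma^{t_*}}{H^{t_*}}\to\lambda$. Relative entropy is nonnegative. So by \eqref{eq:immse}--\eqref{eq:upper} and Fatou's lemma, both claims follow once we show that
\[
\liminf\mmse_\nu(\theta)\ge1-q(\theta)\qquad\text{for each }\theta>0 .
\]
Fix $\theta$, and run the sampler with the field $y$ from time $t_*$, as in Section~\ref{sec:local}. We may pass to subsequences freely.

\emph{Step 1: the law of the run barely moves.} By the chain rule, the quantity in (ii) is the mean relative entropy of the law of $\sigma^0$ given $(J,w^0)$ with respect to $\pi(\cdot\mid w^0)$. Under both laws $y$ is generated from $\sigma^0$ by the same channel. So the law of $\sigma^0$ given $(J,y,w^0)$ also has mean relative entropy $o(n)$ with respect to $\pi^y(\cdot\mid w^0)$. The latter is a product measure, and it is the conditional law of $\sigma^1$.

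Marton's inequality~\cite{Mar} states that a law at relative entropy $D$ from a product measure on the cube can be coupled with it so that the expected fraction of disagreements is at most $\sqrt{D/2n}$. Hence, given $(J,y)$, the laws of $\sigma^0$ and $\sigma^1$ can be coupled at mean distance $o(1)$. By Lemma~\ref{lem:conc}(a), the same is true of $(\sigma^0,w^0)$ and $(\sigma^k,w^k)$ for each fixed $k$.

This has two consequences. First, by (i), the empirical law of $\sigma_i^k(H_i^k+y_i)$ converges to $\cN(\lambda+\theta,\lambda+\theta)$ for each $k$. Second, $\E[\sigma^k\mid J,y]$ is asymptotically the same for all $k$. By Jensen's inequality, for all fixed $k$ and $L$,
\begin{equation}\label{eq:jensen}
1-\mmse_\nu(\theta)\le\E\Big\|\frac1L\sum_{l=0}^{L-1}\sigma^{k+l}\Big\|^2+o(1).
\end{equation}

\emph{Step 2: its self-overlap is $q(\theta)$.} Take a limit in law of $\Pi_k$, first as $n\to\infty$ and then as $k\to\infty$. By Proposition~\ref{prop:stat}, the limit is almost surely in $\cS$. By Step 1, it satisfies $\sigma^0(H^0+y)\sim\cN(\lambda+\theta,\lambda+\theta)$. Lemma~\ref{lem:tap} writes this variable as the sum of $\sigma^0(A+y)$ and an independent $\cN(\lambda b,\lambda b)$. Dividing characteristic functions gives
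\[
\sigma^0(A+y)\sim\cN(a,a),\qquad a=\theta+\lambda(1-b)=\theta+\frac{\alpha\lambda^2q}{1+\alpha\lambda q}.
\]
Hence $q=\bE[\sigma^0m]=\bE\tanh(\sigma^0(A+y))=\psi(a)$. So $q$ solves \eqref{eq:fp}, and $q=q(\theta)$ almost surely. The right side of \eqref{eq:jensen} therefore tends to $q(\theta)$ as $n$, then $k$, then $L$ tend to infinity.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
In case (1) let $\tau=0$ and $\cG_n'=\cG_n$. In case (2) use $\tau$ and $\cG_n'$ from Section~\ref{sec:escape}. Consider any limit of $\Pi_\tau$ along realizations in $\cG_n'$. Under it, the law of $\sigma^kH^k$ tends to $\cN(\lambda,\lambda)$ as $k\to\infty$. This follows from Corollary~\ref{cor:class}(c) in case (1) and from Proposition~\ref{prop:conv} in case (2). By the portmanteau theorem, any limit in law of $\Pi_\tau$ gives mass at least $1-2\eps$ to the set of such limits. As $\eps$ is arbitrary, the convergence in $k$ holds almost surely for any limit in law.

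Given a subsequence of $n$, pass to a further one along which $\Pi_\tau$ converges in law. We may also assume that for each $k\ge1$ the quantity in (ii) for $t_*=\tau+k$, divided by $n$, has a limit. These limits are summable in $k$, because relative entropy decreases along the chain started at $\sigma^{\tau+1}$ and is at most $n(\log2+\|J\|^2)$. So if $k_n\to\infty$ slowly enough, Proposition~\ref{prop:rigid} applies to $t_*=\tau+k_n$. In case (1) we can take $k_n\le t_n$, and the claim follows.

In case (2), take $k_n=o(\log n)$, $C_0=1/\omega$ and $t\ge C_0\log n$. By Proposition~\ref{prop:escape}, $\p(t_*>t)\to0$. Decompose $\nu_t$ according to the value of $\tau$. By convexity and data processing,
\[
\E\KL(\nu_t\|\pi)\le\E\KL\big(\mathrm{Law}(\sigma^{t_*}\mid J,\tau)\,\|\,\pi\big)+o(n)\le\E\KL\big(\mathrm{Law}(\sigma^{t_*}\mid J)\,\|\,\pi\big)+\log(T+1)+o(n).
\]
The right side is $o(n)$, uniformly in $t$. The subsequence was arbitrary, so the upper bounds follow. We have also shown that $\E\cH(\pi)/n\to\cH_*$.
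\end{proof}

\subsection{Bayes optimality and the lower bound}
From now on $x$ is uniformly random again.

\begin{proof}[Proof of Theorem~\ref{thm:bayes}]
We use only that $\sigma$ is independent of $x$ given $J$, and that its law $\nu$ satisfies $\E\KL(\nu\|\pi)=o(n)$. Then the law of $(J,\sigma,z)$ has relative entropy $o(n)$ with respect to that of $(J,x,z)$. So an event of probability $Ce^{-cn}$ for $x$ has probability $o(1)$ for $\sigma$.

In particular $|J^T\sigma|^2/(\kappa n)\to\lambda$, and \eqref{eq:kl} gives $\E\cH(\nu)/n\to\cH_*$. Also, the conclusion of Lemma~\ref{lem:amp} holds for $\sigma$ with probability $1-o(1)$, so $\limsup\mmse_\nu(\theta)\le1-q(\theta)$ for $\theta>0$. By \eqref{eq:immse}, the integrals of the two sides agree in the limit. Since $\mmse_\nu$ is monotone and $q(\cdot)$ is continuous, $\mmse_\nu(\theta)\to1-q(\theta)$ for every $\theta>0$.

Fix $\delta>0$. Because $-\mmse_\nu'(\theta)=\E\|\Cov(\sigma\mid J,y)\|_F^2/n$, there is $\theta_n\le\delta$ with $\E\|\Cov(\sigma\mid J,y)\|_F^2\le n/\delta$. For this $\theta_n$ let $\hat\sigma=\E[\sigma\mid J,y]$. Then $\E\|\hat\sigma\|^2\le q(\delta)+o(1)$. Moreover $\ip e{\sigma-\hat\sigma}\to0$ in $L^2$ for any $e\in[-1,1]^n$ that is independent of $\sigma$ given $(J,y)$.

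Apply this with $e=\mu(J)$, the estimator of Lemma~\ref{lem:amp} for $\theta=0$. We obtain
\[
\E\min_\pm\|\hat\sigma\pm\mu\|^2\le q(\delta)-q_*+3\eps+o(1).
\]
The same bound holds for the vector $\hat x$ built from $x$ with independent noise. Now $\ip\sigma x-\ip{\hat\sigma}{\hat x}\to0$ in $L^2$, and
\[
\E[\sigma\sigma^T\mid J]=\E[\hat\sigma\hat\sigma^T+\Cov(\sigma\mid J,y)\mid J],
\]
with the same formula for $x$. So both conditional second moments are close to $\mu\mu^T$, and $|\ip\sigma x|$ is close to $\|\mu\|^2$. Letting $\delta,\eps\to0$ proves both claims.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
By \eqref{eq:slow}, $M_t\to0$ in probability for $t=\lfloor c_0\log n\rfloor$ if $c_0$ is small. If $D_n(t)\to0$ along a subsequence, the preceding proof would give $|M_t|\to q_*>0$ along it, a contradiction.
\end{proof}

\appendix
\section{Deferred estimates for the spiked matrix model}\label{app}

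\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
The norm bounds follow from standard Gaussian tail bounds for $W$, $u$ and the $\chi^t$.

Condition on $J$ and on all iterates other than $\sigma^t$, and assume that they satisfy the norm bounds. The law of $\sigma^t$ is then proportional to $e^{f(\sigma)}$, where
\[
f(\sigma)=\sigma^T(H^{t-1}+H^t)-\frac{|J^T\sigma|^2}{2\kappa},\qquad H^{-1}=0 .
\]
Fix $\sigma$ and flip each coordinate independently with probability $\delta$. The resulting law has entropy at least $n\delta\log(1/\delta)$, and the mean of $f$ under it is at least $f(\sigma)-C\delta n$. For small $\delta$, the Gibbs variational principle then shows that every atom of the conditional law has mass at most $e^{-c_1n}$, for some $c_1>0$.

The points of bounded norm within distance $c$ of a given $T$-dimensional subspace are covered by $e^{o(n)}$ balls of radius $2c$. For small $c$, each ball contains at most $e^{c_1n/2}$ sign vectors. This proves the claim for $\sigma^t$.

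Similarly, the conditional density of $w^t$ is $e^{-V}$ with $0\preceq\nabla^2V\preceq\kappa+\|J\|^2$, so it is bounded by $C^d$. A ball of radius $2c$ for $\|\cdot\|$ has volume at most $(Cc)^d$. The same covering proves the claim for $w^t$ when $c$ is small. A union bound over $t\le T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:amp}]
If $q(\theta)=0$, take $\mu=0$. Otherwise we use Bayes AMP. It alternates multiplications by $J$ and $J^T$ with coordinatewise Lipschitz maps, namely $\tanh(\cdot+y_i)$ and a linear map, and with linear corrections whose coefficients may be taken deterministic. It is started from $\tanh(y)$ when $\theta>0$, and from the top singular vector of $J$ when $\theta=0$ and $\alpha\lambda^2>1$.

We use its state evolution, proved in \cite{BM,FR} in the first case and in \cite{MV} in the second. It states that the $k$th label estimate $\mu^k$ satisfies $\|\mu^k\|^2\to q^{(k)}$ and $\ip{\mu^k}x\to q^{(k)}$ in probability, up to a global sign when $\theta=0$. Here $q^{(0)}>0$, and $q^{(k+1)}$ is the right side of \eqref{eq:fp} evaluated at $q^{(k)}$. By concavity $q^{(k)}\to q(\theta)$. Take $\mu=\mu^k$ with $|q^{(k)}-q(\theta)|<\eps/2$.

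It remains to make the failure probability exponentially small. Fix $x$. Consider the set of $(W,u,z)$ on which $\|J\|,\|y\|\le C$ and, when $\theta=0$, the top two singular values of $J$ differ by at least $c$. This set has probability $1-Ce^{-cn}$. Indeed, singular values concentrate, and the top two have distinct limits when $\alpha\lambda^2>1$~\cite{BGN}. On this set the top singular vector, taken up to sign, is a Lipschitz function of $J$ in operator norm. When $\theta=0$, the iterate $\mu^k$ is odd in that vector. Hence the two quantities in the lemma are $C/\sqrt n$-Lipschitz functions of $(W,u,z)$ on this set, for the Euclidean norm. We extend them to the whole space with the same constant and apply Gaussian concentration.
\end{proof}

\end{document}
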